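\documentclass[11pt]{article}

\usepackage[a4paper,left=2.3cm,right=2.3cm,top=2.8cm,bottom=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\calN}{\mathcal{N}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\load}{\operatorname{load}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\up}{\operatorname{up}}
\newcommand{\len}{\operatorname{len}}

\title{Additive One Approximation for Minimum Degree Spanning Tree\\ in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

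\begin{document}

\maketitle

\begin{abstract}
In the minimum degree spanning tree problem, we are given a connected undirected graph with $n$ nodes and $m$ edges, and we look for a spanning tree whose maximum degree is as small as possible. Computing the optimum $\Delta^\star$ is NP-hard.

F\"urer and Raghavachari showed in 1992 how to find a spanning tree of maximum degree at most $\Delta^\star+1$ in $\tilde O(mn)$ time. In 2026, this running time was improved to $\tilde O(mn^{3/4})$ by Bhattacharya, Farokhnejad and Wang, and then to $\tilde O(mn^{2/3})$ by Bhattacharya, Farokhnejad, Saranurak and Wang.

We give a deterministic algorithm with the same degree guarantee that runs in $m^{1+o(1)}$ time, which is optimal up to a subpolynomial factor. It also handles Steiner trees and non-uniform degree bounds.

For given degree bounds, the algorithm consists of one depth-first search, one \emph{maximum flow} computation in a network of linear size, and a linear time rounding step.
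\end{abstract}

\tableofcontents
\newpage

\section{Introduction}\label{sec:intro}

Let $G=(V,E)$ be a connected undirected graph with $n$ nodes and $m$ edges. The \emph{minimum degree spanning tree} (MDST) problem asks for a spanning tree of $G$ with the smallest possible maximum degree. We denote this optimum by $\Delta^\star$. Since $\Delta^\star\le 2$ holds exactly when $G$ has a Hamiltonian path, no polynomial time algorithm can guarantee a bound better than $\Delta^\star+1$, unless $\mathrm{P}=\mathrm{NP}$.

F\"urer and Raghavachari~\cite{FR92,FR94} attained this bound in $\tilde O(mn)$ time,\footnote{The notation $\tilde O(\cdot)$ suppresses factors polylogarithmic in $n$.} and Duan and Pettie~\cite{DP20}, among others, asked whether near-linear time is possible. The first polynomial improvement is due to Bhattacharya, Farokhnejad and Wang~\cite{BFW26}, whose algorithm takes $\tilde O(mn^{3/4})$ time. Bhattacharya, Farokhnejad, Saranurak and Wang~\cite{BFSW26} then obtained $\tilde O(mn^{2/3})$, which is the best previous bound that we know of.

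We settle the running time up to a subpolynomial factor.

\begin{theorem}\label{thm:main}
A spanning tree of $G$ with maximum degree at most $\Delta^\star+1$ can be computed deterministically in $m^{1+o(1)}$ time.
\end{theorem}

The theorem follows from a linear time reduction to maximum flow, combined with the flow algorithm of~\cite{CKL22,BCK23}. The reduction applies to a more general problem. We are given a nonempty set $U\subseteq V$ of \emph{terminals} and a bound $b(v)\in\{1,\dots,n\}$ for every node $v$. A \emph{Steiner tree} is a sub-tree of $G$ that contains every terminal. For $W\subseteq V$, let $\kappa(W)$ be the number of components of $G-W$ that contain a terminal. We call $W$ an \emph{obstruction} if
\begin{equation}\label{eq:obstruction}
\kappa(W)\ \ge\ 2+\sum_{w\in W}\bigl(b(w)-1\bigr).
\end{equation}
An obstruction certifies that no Steiner tree obeys the bounds $b$ (see Observation~\ref{obs:obstruction}).

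\begin{theorem}\label{thm:reduction}
There is a deterministic algorithm that, given $(G,U,b)$, returns either
\begin{enumerate}
\item a Steiner tree $T$ with $\deg_T(v)\le b(v)+1$ for all $v\in V(T)$, or
\item an obstruction.
\end{enumerate}
It takes $O(m)$ time, plus the time for a single maximum flow computation in a directed network with $2n+2$ nodes, at most $m+4n$ arcs, and integer capacities at most $2n$.
\end{theorem}

\paragraph{Remark.}
The case $U=V$ of Theorem~\ref{thm:reduction} is the \emph{bounded degree spanning tree} problem. Theorem~\ref{thm:main}, and the two results below, also hold for the minimum degree Steiner tree problem, with the same proofs.

\medskip
The improvement over~\cite{BFSW26} does not depend on interior point methods. Our networks have enough structure to be solved faster with blocking flows alone.

\begin{theorem}\label{thm:blocking}
A spanning tree of $G$ with maximum degree at most $\Delta^\star+1$ can be computed in $\tilde O(m\sqrt n)$ time by a deterministic combinatorial algorithm.
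\end{theorem}

Other known flow algorithms give a near-linear bound for graphs with $m\ge n^{3/2}$, and a parallel algorithm.

\begin{corollary}\label{cor:other}
With high probability, a spanning tree of $G$ with maximum degree at most $\Delta^\star+1$ can be computed (a) in $\tilde O(m+n^{3/2})$ time, and (b) in polylogarithmic parallel time with polynomially many processors.
\end{corollary}

\paragraph{What Remains Open.}
We do not obtain $\tilde O(m)$ time on all graphs. The subpolynomial overhead in Theorem~\ref{thm:main} comes from the flow algorithm, apart from one logarithmic factor, so an $\tilde O(m)$ time maximum flow algorithm would remove it. Some progress on flows also appears to be necessary. In Appendix~\ref{app:balancing} we show that an $\tilde O(m)$ time algorithm for our problem would solve bipartite load balancing to within additive error two in near-linear time. We do not know of such an algorithm for load balancing.

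\paragraph{Other Related Work.}
Near-linear time is known for weaker degree guarantees. Duan, He and Zhang~\cite{DHZ20} obtained degree $(1+\epsilon)\Delta^\star+O(\epsilon^{-2}\log n)$ in $\tilde O(m/\epsilon^7)$ time. Chekuri, Quanrud and Torres~\cite{CQT21} approximated the LP relaxation in $\tilde O(m/\epsilon^2)$ time. The algorithm of~\cite{BFSW26} finds a tree of degree at most $\lceil(1+\epsilon)\Delta^\star\rceil+1$ in $\tilde O(m/\epsilon^2)$ time. This is incomparable with Theorem~\ref{thm:main}: it is faster for constant $\epsilon$, but its degree bound is always at least $\Delta^\star+2$. For the version with edge costs, which we do not consider, see Goemans~\cite{Goe06} and Singh and Lau~\cite{SL07}.

Matchings and flows have been applied to low degree trees before. F\"urer and Raghavachari~\cite{FR90} used them in a parallel $O(\log n)$-approximation for MDST, and Fekete et al.~\cite{FKK97} used them to reduce degrees in metric instances. Obstructions of the form~\eqref{eq:obstruction} go back to Win~\cite{Win89} and to~\cite{FR92}. Covering the edges of a rooted tree by edges that lead to ancestors is a standard device in connectivity augmentation~\cite{FJ81,KV94}, and our rounding step is a low-point computation in the sense of Tarjan~\cite{Tar72}. What we add is that such a cover of a depth-first search tree, with degree constraints at the \emph{upper} endpoints only, is a relaxation of MDST that can be rounded with a loss of one.

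\section{Notations and Preliminaries}\label{sec:prelim}

The input graph $G$ is simple and connected, and $n\ge2$. For a subgraph $H$, we write $V(H)$ for its node set and $\deg_H(v)$ for the degree of $v$ in $H$. We work with a general instance $(G,U,b)$ throughout. A reader interested only in MDST can take $U=V$ and $b\equiv\Delta^\star$. We say that a Steiner tree $T$ \textbf{obeys} $b$ if $\deg_T(v)\le b(v)$ for all $v\in V(T)$.

\begin{observation}\label{obs:obstruction}
If there is an obstruction, then no Steiner tree obeys $b$.
\end{observation}

\begin{proof}
Let $T$ be a Steiner tree that obeys $b$, and let $W\subseteq V$. Deleting a node of degree $d$ from a forest changes its number of components by $d-1$. Since $b\ge1$, the forest $T-W$ therefore has at most $1+\sum_{w\in W}(b(w)-1)$ components. Every component of $G-W$ that contains a terminal contains one of these components. So $W$ violates~\eqref{eq:obstruction}.
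\end{proof}

\subsection{Basic Building Blocks: Depth-First Search Trees and Covers}\label{sec:blocks}

Fix a terminal $r$, and let $S$ be any depth-first search tree of $G$ with root $r$. Unless we say otherwise, the words \emph{parent}, \emph{child}, \emph{ancestor}, \emph{descendant} and \emph{depth} refer to $S$. Every node counts as its own ancestor and descendant. We write $p(v)$ for the parent of a node $v\ne r$, and $D_v$ for the set of descendants of $v$.

We use only one property of $S$: \emph{every edge of $G$ joins a node to one of its proper ancestors}~\cite{Tar72}. We always write an edge as $(u,z)$, where the \textbf{lower} endpoint $u$ is a descendant of the \textbf{upper} endpoint $z$. This applies to the edges of $S$ as well.

An edge $(u,z)$ \textbf{covers} a node $v$ if $u\in D_v$ and $z\notin D_v$. In this case $z$ is a proper ancestor of $v$, because both $z$ and $v$ are ancestors of $u$. Let
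\[
R:=\{v\in V\setminus\{r\} : D_v\cap U\neq\emptyset\},\qquad q:=|R|\le n-1.
\]
We call the nodes of $R$ \textbf{essential}. Every terminal other than $r$ is essential, and so is every ancestor of an essential node, other than $r$. Define the \textbf{budget} of a node by
\[
c(r):=b(r),\qquad c(z):=b(z)-1\quad\text{for } z\ne r.
\]

\begin{definition}[Cover]\label{def:cover}
A set $F\subseteq E$ is a \textbf{cover} if every essential node is covered by an edge of $F$. Let $\load_F(z)$ be the number of edges of $F$ whose upper endpoint is $z$. The cover is \textbf{valid} if $\load_F(z)\le c(z)$ for all $z\in V$.
\end{definition}

\subsection{Flow Subroutines}

A \textbf{network} is a directed multigraph with a source $s$, a sink $t$, and nonnegative integer capacities. All our flows are integral $s$--$t$ flows. The \textbf{support} of a flow is the set of arcs that carry positive flow. A flow is \textbf{blocking} if it saturates an arc on every $s$--$t$ path of the network. We use the following published results.

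\begin{theorem}\label{thm:flows}
Consider a network with $N$ nodes, $M\ge N-1$ arcs, and capacities bounded by a polynomial in $N$.
\begin{enumerate}
\item\label{flow:det} \textup{\cite{BCK23}} A maximum flow can be computed deterministically in $M^{1+o(1)}$ time.
\item\label{flow:dense} \textup{\cite{BLL21}} With high probability, a maximum flow can be computed in $\tilde O(M+N^{3/2})$ time.
\item\label{flow:block} \textup{\cite{ST83}} If the network is acyclic, then a blocking flow can be computed deterministically in $O(M\log N)$ time.
\item\label{flow:acyclic} \textup{\cite{ST83}} Given a flow $f$, a flow $f'\le f$ with the same value and with acyclic support can be computed deterministically in $O(M\log N)$ time.
\end{enumerate}
\end{theorem}

\section{Technical Overview}\label{sec:overview}

The algorithms of~\cite{BFW26,BFSW26} maintain a forest of maximum degree $\Delta^\star+1$ and merge its components along augmenting chains. To make room at one node of a chain, they may have to rearrange a whole region of the forest. Other chains cannot rely on that region until it has been rebuilt, and this limits the progress of each pass over the graph.

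We do not maintain a forest. We fix $S$ once, solve a flow problem defined by $S$, and build the output tree at the very end. In this section, let $U=V$ and $b\equiv\Delta^\star$, and let $T^\star$ be an optimal spanning tree, rooted at $r$. Note that each node $z$ has at most $c(z)$ children in $T^\star$.

\subsection{Our Key Insight (Under a Simplifying Assumption)}

\begin{assumption}\label{ass:caterpillar}
The tree $S$ consists of a path that starts at $r$, which we call the spine, and of leaves attached to the spine.
\end{assumption}

No two leaves of $S$ are adjacent in $G$, so the $T^\star$-parent of each leaf lies on the spine. Hence the leaves can be assigned to neighbors on the spine so that each spine node $z$ receives at most $c(z)$ of them. One maximum flow computation finds such an assignment. We return the spine together with the assignment edges. A spine node other than $r$ has degree at most $2+(\Delta^\star-1)$, and $r$ has degree at most $1+\Delta^\star$.

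Thus the additive one can be spent on a \emph{path} that has nothing to do with $T^\star$. The optimal tree is needed only to show that the remaining pieces can be attached within the budgets.

\subsection{Overview of Our Algorithm (Without Any Simplifying Assumption)}

In general, we split $V\setminus\{r\}$ into many downward paths of $S$. We attach each path by an edge from its bottom node to a node strictly above its top node. A node then has at most two edges from its own path, counting the attaching edge, plus one edge for each path that is attached to it. So we want at most $c(z)$ paths to be attached to each node $z$. There are two difficulties.

\medskip\noindent\textbf{Challenge I: The Paths and Their Attachments Depend on Each Other.}
A path must end at the lower endpoint of its attaching edge. But until the paths are chosen, we do not know which nodes are top nodes and need such an edge. We avoid this circularity by asking for an edge that leaves $D_v$ for \emph{every} node $v\neq r$, that is, for a cover. The paths can be read off from any cover. Moreover, $T^\star$ contains a valid cover, because its route from $v$ to $r$ can leave $D_v$ only by stepping to a proper ancestor of $v$.

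\medskip\noindent\textbf{Challenge II: One Edge Covers Many Nodes.}
The budgets may be too small to give every node an edge of its own, so finding a valid cover is not simply an assignment problem. However, an edge $(u,z)$ forms a cycle with the path of $S$ from $z$ down to $u$, and it covers exactly the nodes that this path enters. A cover is therefore a circulation that goes up along edges of $G$, goes down along $S$, and enters every node $v\ne r$ from its parent at least once. The budgets become capacities, and the standard transformation for lower bounds yields a maximum flow problem.

\section{Our Algorithm}\label{sec:algorithm}

The algorithm rests on three lemmas. The first says that valid covers are a relaxation of the problem, the second rounds the relaxation, and the third solves it. We prove Lemma~\ref{lem:relax} here. Lemmas~\ref{lem:round} and~\ref{lem:flow} are proved in Sections~\ref{sec:round} and~\ref{sec:flow}, respectively.

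\begin{lemma}\label{lem:relax}
If some Steiner tree obeys $b$, then there is a valid cover.
\end{lemma}

\begin{proof}
Let $T^\star$ be such a tree, and root it at $r$. Let $F$ consist of the edges $(u,z)$ of $T^\star$ whose upper endpoint $z$ is the $T^\star$-parent of $u$. Then $\load_F(z)$ is at most the number of children of $z$ in $T^\star$, which is at most $c(z)$.

Let $v$ be essential. Start at a terminal in $D_v$ and follow $T^\star$-parents to $r$. Since $r\notin D_v$, some step goes from a node $u\in D_v$ to its $T^\star$-parent $z\notin D_v$. The node $z$ is not a descendant of $u$, so it is the upper endpoint of this edge. Hence $(u,z)$ belongs to $F$, and it covers $v$.
\end{proof}

\begin{lemma}\label{lem:round}
Given a valid cover, we can compute in $O(m)$ time a Steiner tree $T$ with $\deg_T(v)\le b(v)+1$ for all $v\in V(T)$.
\end{lemma}

\begin{lemma}\label{lem:flow}
In $O(m)$ time we can construct a network $\calN$ with $2n+2$ nodes, at most $m+4n$ arcs, and capacities at most $2n$, in which every flow has value at most $q$. It has the following properties.
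\begin{enumerate}
\item\label{item:tocover} Given a flow of value $q$, we can compute a valid cover in $O(m)$ time.
\item\label{item:toflow} If there is a valid cover, then there is a flow of value $q$.
\item\label{item:tocut} Given a maximum flow of value less than $q$, we can compute an obstruction in $O(m)$ time.
\end{enumerate}
\end{lemma}

\subsection{Description of Our Algorithm}\label{sec:description}

On input $(G,U,b)$, we perform the following steps.
\begin{enumerate}
\item Choose a terminal $r$, and compute a depth-first search tree $S$ with root $r$.
\item Construct the network $\calN$ of Lemma~\ref{lem:flow}, and compute a maximum flow in it.
\item If the flow has value $q$, then convert it into a valid cover, and return the tree given by Lemma~\ref{lem:round}. Otherwise, return the obstruction given by Lemma~\ref{lem:flow}.
\end{enumerate}

\subsection{Analysis of Our Algorithm: Proofs of Theorems~\ref{thm:main} and~\ref{thm:reduction}}\label{sec:analysis}

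By Lemmas~\ref{lem:round} and~\ref{lem:flow}, the output is correct, and all the work outside the flow computation takes $O(m)$ time. This proves Theorem~\ref{thm:reduction}.

For Theorem~\ref{thm:main}, set $U=V$. For $k\in\{1,\dots,n\}$, say that $k$ \emph{succeeds} if the algorithm returns a tree on the bounds $b\equiv k$, and that $k$ \emph{fails} otherwise. By convention, $0$ fails. By Observation~\ref{obs:obstruction}, a value $k$ can fail only if $k<\Delta^\star$. In particular, $n$ succeeds. A binary search that maintains a failing lower end and a succeeding upper end finds, after $O(\log n)$ calls, a value $k$ that succeeds while $k-1$ fails. Then $k\le\Delta^\star$, and the tree returned for $k$ has maximum degree at most $k+1\le\Delta^\star+1$.

With part~\ref{flow:det} of Theorem~\ref{thm:flows}, each call takes $m^{1+o(1)}$ time. This proves Theorem~\ref{thm:main}. Using part~\ref{flow:dense} instead proves Corollary~\ref{cor:other}(a). The same argument applies to any terminal set with $|U|\ge2$, with $\Delta^\star$ denoting the least maximum degree of a Steiner tree. Corollary~\ref{cor:other}(b) is proved in Appendix~\ref{app:parallel}.

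\section{From a Cover to a Tree: Proof of Lemma~\ref{lem:round}}\label{sec:round}

Let $F$ be a valid cover.

\subsection{The Path Decomposition}

Order the edges of $F$ by increasing depth of their upper endpoints, and break ties by a fixed numbering of the edges. For a node $v\ne r$, let $F_v$ be the set of edges of $F$ whose lower endpoint lies in $D_v$. If $F_v\ne\emptyset$, let $e(v)$ be its first edge in our order. Otherwise, $e(v)$ is undefined.

\begin{claim}\label{cl:covers}
For every essential node $v$, the edge $e(v)$ is defined and covers $v$.
\end{claim}

\begin{proof}
Some edge of $F$ covers $v$. This edge belongs to $F_v$, and its upper endpoint has smaller depth than $v$. So the upper endpoint of $e(v)$ also has smaller depth than $v$, and hence lies outside $D_v$.
\end{proof}

Define $F':=\{e(v):v\in R\}$. For each $e\in F'$, let $P_e:=\{v\ne r: e(v)=e\}$. The sets $P_e$ are pairwise disjoint, and their union contains $R$.

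\begin{claim}\label{cl:path}
Let $e=(u,z)\in F'$. Then $P_e$ is the node set of the path in $S$ from an essential node $h(e)$ down to $u$. Moreover, $z$ is a proper ancestor of $h(e)$, and $z\in R\cup\{r\}$.
\end{claim}

\begin{proof}
Every node $v\in P_e$ is an ancestor of $u$, because $e\in F_v$. Let $h(e)$ be the node of least depth in $P_e$, and let $v$ be any node on the path from $h(e)$ down to $u$. Then $e\in F_v\subseteq F_{h(e)}$. Since $e$ is the first edge of $F_{h(e)}$, it is also the first edge of $F_v$, and so $v\in P_e$. This shows that $P_e$ is the node set of that path.

By the definition of $F'$, the set $P_e$ contains an essential node. The node $h(e)\ne r$ is an ancestor of it, so $h(e)$ is essential too. By Claim~\ref{cl:covers}, the edge $e$ covers $h(e)$. Thus $z$ is a proper ancestor of the essential node $h(e)$, which also gives $z\in R\cup\{r\}$.
\end{proof}

\subsection{The Tree and Its Degrees}

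For $e=(u,z)\in F'$, let $Q_e$ be the path in $G$ that goes from $h(e)$ down to $u$ along $S$ and then follows the edge $e$ to $z$. By Claim~\ref{cl:path}, it is a simple path with node set $P_e\cup\{z\}$. Let $T$ be the union of the node $r$ and all the paths $Q_e$, for $e\in F'$.

\begin{claim}\label{cl:tree}
$T$ is a Steiner tree.
\end{claim}

\begin{proof}
Start with the single node $r$, and add the paths $Q_e$ in non-decreasing order of the depth of $h(e)$. We show by induction that, at every stage, the current graph is a tree whose nodes are $r$ and the nodes of the sets $P_e$ added so far.

Consider the step that adds $Q_e$, where $e=(u,z)$. The nodes of $P_e$ are all new, since these sets are disjoint and avoid $r$. We claim that $z$ is already present. This is clear if $z=r$. Otherwise $z\in R$, so $z\in P_{e'}$ for the edge $e':=e(z)\in F'$. The node $h(e')$ is an ancestor of $z$, which is a proper ancestor of $h(e)$. So $Q_{e'}$ was added before $Q_e$. It follows that $Q_e$ meets the current tree exactly in its end node $z$, and the result is again a tree.

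The final tree contains $R\cup\{r\}$, and therefore contains every terminal.
\end{proof}

\begin{claim}\label{cl:degree}
Every node $x\in V(T)$ satisfies $\deg_T(x)\le b(x)+1$.
\end{claim}

\begin{proof}
A path $Q_e$ contains $x$ only if $x\in P_e$ or $x$ is the upper endpoint of $e$. There is at most one path of the first kind, and it contributes at most two to the degree of $x$. There are at most $\load_F(x)\le c(x)$ paths of the second kind, and each contributes one. For $x\ne r$, this gives $\deg_T(x)\le 2+c(x)=b(x)+1$. The root lies in no set $P_e$, so $\deg_T(r)\le c(r)=b(r)$.
\end{proof}

\paragraph{Running Time.}
The edge $e(v)$ is the first among the edges of $F$ with lower endpoint $v$ and the edges $e(w)$ for the children $w$ of $v$. One bottom-up pass over $S$ thus computes all the edges $e(v)$ in $O(m)$ time. The tree $T$ consists of $F'$ and of the edges $(v,p(v))$ with $p(v)\neq r$ and $e(v)=e(p(v))\in F'$. This completes the proof of Lemma~\ref{lem:round}.

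\section{Computing a Valid Cover: Proof of Lemma~\ref{lem:flow}}\label{sec:flow}

\subsection{The Network}

The nodes of $\calN$ are $s$, $t$, and two nodes $v$ and $\hat v$ for each $v\in V$. There are five kinds of arcs.
\begin{itemize}
\item For each $v\ne r$, a \textbf{down arc} $p(v)\to v$ of capacity $2n$.
\item For each edge $(u,z)\in E$, an \textbf{up arc} $u\to\hat z$ of capacity $2n$.
\item For each $z\in V$, a \textbf{gate} $\hat z\to z$ of capacity $c(z)$.
\item For each $v\in R$, a \textbf{source arc} $s\to v$ of capacity $1$.
\item For each $v\in R$, a \textbf{sink arc} $p(v)\to t$ of capacity $1$. We call it the sink arc \emph{of $v$}.
\end{itemize}
The bounds on the size and the construction time are immediate. Every flow has value at most $q$, and a flow of value $q$ saturates all source arcs and all sink arcs.

\subsection{Proof of the First Property}\label{sec:first}

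Let $f$ be a flow of value $q$, and let $F$ be the set of edges whose up arcs carry positive flow. Each edge of $F$ with upper endpoint $z$ brings at least one unit into $\hat z$, and the only arc leaving $\hat z$ is its gate. Hence $\load_F(z)\le c(z)$.

Let $v$ be essential, and consider the node set $X_v:=\{w,\hat w: w\in D_v\}$. The source arcs bring $|R\cap D_v|$ units into $X_v$. The sink arc of $w\in R$ leaves $X_v$ exactly when $w\in D_v\setminus\{v\}$, so the sink arcs take only $|R\cap D_v|-1$ units out of $X_v$. By flow conservation, some other arc leaving $X_v$ carries positive flow. No down arc or gate leaves $X_v$. So this arc is an up arc $u\to\hat z$ with $u\in D_v$ and $z\notin D_v$. Then $(u,z)\in F$ covers $v$. Hence $F$ is a valid cover.

\subsection{Proof of the Second Property}

We prove a slightly stronger statement, which we will need in Section~\ref{sec:blocking}.

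\begin{claim}\label{cl:smallflow}
If there is a valid cover, then $\calN$ has a flow of value $q$ in which the up arcs carry at most $q$ units in total, and so do the gates.
\end{claim}

\begin{proof}
By keeping one covering edge for each essential node, we obtain a valid cover $F$ with $|F|\le q$. Let $\cov(v)$ be the number of edges of $F$ that cover $v$, so that $\cov(r)=0$. Let $\up(v)$ be the number of edges of $F$ with lower endpoint $v$.

Put one unit on every source arc, on every sink arc, and on the up arc of every edge of $F$. Put $\load_F(z)$ units on the gate of $z$. On the down arc into $v$, put $\cov(v)-1$ units if $v\in R$, and $\cov(v)$ units otherwise. All these amounts are nonnegative and within the capacities, because $F$ is a valid cover and $|F|\le q<2n$.

Flow is conserved at each node $\hat z$ by the definition of $\load_F(z)$. At a node $v\in V$, the inflow is $\cov(v)+\load_F(v)$, and the outflow is $\up(v)+\sum_{w}\cov(w)$, where $w$ ranges over the children of $v$. Both expressions count the edges of $F$ whose lower endpoint is a descendant of $v$ and whose upper endpoint is an ancestor of $v$. Indeed, the first splits these edges according to whether the upper endpoint is $v$, and the second according to whether the lower endpoint is $v$. So flow is conserved at $v$. Finally, the up arcs carry $|F|\le q$ units in total, and so do the gates.
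\end{proof}

\subsection{Proof of the Third Property}

Suppose that a maximum flow has value less than $q$. Let $X$ be the set of nodes reachable from $s$ in its residual network, which we find in $O(m)$ time. The arcs leaving $X$ have total capacity less than $q$. In particular, no down arc and no up arc leaves $X$. Define
\[
Y:=X\cap V,\qquad W:=\{z\in V:\hat z\in X,\ z\notin X\},\qquad A:=\{v\in R: v\in Y,\ p(v)\notin Y\}.
\]
We show that $W$ is an obstruction.

Since no down arc leaves $X$, the set $Y$ is closed under taking descendants. Thus each $v\in R$ satisfies exactly one of the three conditions $v\notin Y$, $p(v)\in Y$, and $v\in A$. The source arc $s\to v$ leaves $X$ only in the first case, and the sink arc of $v$ leaves $X$ only in the second. The gates leaving $X$ are those of the nodes in $W$. The capacity of the cut is therefore $q-|A|+\sum_{w\in W}c(w)$, and we obtain
\begin{equation}\label{eq:hall}
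|A|\ \ge\ 1+\sum_{w\in W}c(w).
\end{equation}

\begin{claim}\label{cl:component}
For each $v\in A$, the set $D_v$ is the node set of a component of $G-W$.
\end{claim}

\begin{proof}
The set $D_v$ induces a connected subgraph. It is contained in $Y$, so it is disjoint from $W$. Consider any edge with exactly one endpoint in $D_v$. Since $D_v$ is closed under taking descendants, this is an edge $(u,z)$ with $u\in D_v$, and $z$ is a proper ancestor of $v$. We have $z\notin Y$, for otherwise $p(v)\in Y$. We also have $\hat z\in X$, because the up arc $u\to\hat z$ does not leave $X$. Hence $z\in W$.
\end{proof}

Claim~\ref{cl:component} gives $|A|$ distinct components of $G-W$. Each of them contains a terminal, and none of them contains $r$. If $r\in W$, then $\sum_{w\in W}c(w)=1+\sum_{w\in W}(b(w)-1)$, and~\eqref{eq:obstruction} follows from~\eqref{eq:hall}. If $r\notin W$, then $\sum_{w\in W}c(w)=\sum_{w\in W}(b(w)-1)$. In this case the component of the terminal $r$ gives $\kappa(W)\ge|A|+1$, and~\eqref{eq:obstruction} again follows from~\eqref{eq:hall}. This completes the proof of Lemma~\ref{lem:flow}.

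\section{A Blocking Flow Implementation: Proof of Theorem~\ref{thm:blocking}}\label{sec:blocking}

The \textbf{volume} of a flow is the total amount that it puts on all the arcs. We first modify $\calN$ so that it has a solution of volume $\tilde O(n)$, whenever a valid cover exists. We then show that $\tilde O(\sqrt n)$ blocking flows suffice for such a network. Let $L:=2n(3+\lceil\log_2 n\rceil)$.

\begin{lemma}\label{lem:shortcut}
In $O(m+n\log n)$ time we can construct a network $\calN'$ with $O(n)$ nodes, $O(m+n\log n)$ arcs, and capacities at most $2n$, in which every flow has value at most $q$. It has the following properties.
\begin{enumerate}
\item Given a flow of value $q$, we can compute a valid cover in $O(m)$ time.
\item If there is a valid cover, then there is a flow of value $q$ and volume at most $L$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:volume}
There is a deterministic algorithm that computes a flow in $\calN'$ in $\tilde O(m\sqrt L)$ time. If $\calN'$ has a flow of value $q$ and volume at most $L$, then the computed flow has value $q$.
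\end{lemma}

\paragraph{Proof of Theorem~\ref{thm:blocking}.}
Given the bounds $b$, run the algorithm of Lemma~\ref{lem:volume}. If it finds a flow of value $q$, then Lemmas~\ref{lem:shortcut} and~\ref{lem:round} give a tree with degrees at most $b+1$. Otherwise there is no valid cover, and by Lemma~\ref{lem:relax} no Steiner tree obeys $b$. This is all that the binary search of Section~\ref{sec:analysis} requires. The total time is $\tilde O(m\sqrt n)$. \qed

\subsection{Shortcutting the Down Arcs: Proof of Lemma~\ref{lem:shortcut}}

List $V$ in a preorder of $S$, so that each set $D_v\setminus\{v\}$ is an interval of the list. Let $\calB$ be a binary tree of height $\lceil\log_2 n\rceil$ whose leaves are the nodes of $V$ in this order, and whose at most $n-1$ internal nodes are new. Each interval of the list is the disjoint union of the leaf sets of $O(\log n)$ nodes of $\calB$, which can be found in $O(\log n)$ time.

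To obtain $\calN'$ from $\calN$, delete the down arcs, add the internal nodes of $\calB$, and add the following \textbf{shortcut arcs}, each of capacity $2n$.
\begin{itemize}
\item An arc from each internal node of $\calB$ to each of its children in $\calB$.
\item For each $v\in V$, an arc from $v$ to each of the $O(\log n)$ nodes of $\calB$ that represent $D_v\setminus\{v\}$.
\end{itemize}
A node $v\in V$ can reach each of its proper descendants by a simple path of at most $1+\lceil\log_2 n\rceil$ shortcut arcs.

For the first property, enlarge the set $X_v$ of Section~\ref{sec:first} by the internal nodes of $\calB$ whose leaves all lie in $D_v$. No shortcut arc leaves the enlarged set, so the argument of that section applies unchanged.

For the second property, take the flow of Claim~\ref{cl:smallflow}. Decompose it into $q$ unit $s$--$t$ paths and some cycles, and discard the cycles. In total, the paths use source arcs, sink arcs, up arcs and gates at most $4q$ times. Each maximal run of down arcs on a path is followed by an up arc or a sink arc, so there are at most $2q$ such runs. Replace each run by a path of at most $1+\lceil\log_2 n\rceil$ shortcut arcs with the same ends. Each shortcut arc then carries at most $2q\le2n$ units. The result is a flow in $\calN'$ of value $q$, and its volume is at most $4q+2q(1+\lceil\log_2 n\rceil)\le L$. \qed

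\subsection{Finding a Flow of Small Volume: Proof of Lemma~\ref{lem:volume}}

We follow the blocking flow method of Dinic~\cite{Din70} and the counting argument of Hopcroft and Karp~\cite{HK73}, with arc lengths in $\{0,1\}$ as in Goldberg and Rao~\cite{GR98}.

Let $f$ be the current flow, initially zero. In the residual network, an unsaturated arc gives a \emph{forward} arc, and an arc with positive flow gives a \emph{backward} arc in the opposite direction. We set $\len(a):=1$ for forward arcs and $\len(a):=0$ for backward arcs. Let $\delta(f)$ be the residual distance from $s$ to $t$ under these lengths.

\medskip\noindent\textbf{Stage I.}
Let $K:=\lceil\sqrt L\rceil$. We perform $K$ \textbf{phases}, and stop early if $t$ becomes unreachable. A phase has three steps.
\begin{enumerate}
\item Compute the residual distance $d(x)$ from $s$ to every node $x$. These labels stay fixed during the phase. Call a residual arc $a=(x\to y)$ \textbf{tight} if $d(x)<\infty$ and $d(y)=d(x)+\len(a)$.
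\item Replace $f$ by a flow $f'\le f$ with the same value and with acyclic support.
\item Compute a blocking flow in the network of tight residual arcs, and augment along it.
\end{enumerate}

\noindent\textbf{Stage II.}
We augment along arbitrary residual $s$--$t$ paths, until there is none left or we have made $K$ augmentations.

\begin{claim}\label{cl:phase}
Each phase takes $\tilde O(m)$ time and increases $\delta(f)$ by at least one.
\end{claim}

\begin{proof}
After Step~1, every residual arc $a=(x\to y)$ with $d(x)<\infty$ satisfies
\begin{equation}\label{eq:labels}
d(y)\le d(x)+\len(a).
\end{equation}

In Step~2, the difference $f-f'$ is a nonnegative circulation. So every arc whose flow decreases lies on a cycle in the support of $f$. The backward arcs of this cycle form a residual cycle of length zero, and hence all its nodes have the same label, possibly $\infty$. Thus Step~2 creates only forward arcs between nodes with equal labels, and~\eqref{eq:labels} is preserved.

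A cycle of tight arcs has length zero, so it consists of backward arcs. There is no such cycle after Step~2. The network in Step~3 is therefore acyclic, and the time bound follows from parts~\ref{flow:block} and~\ref{flow:acyclic} of Theorem~\ref{thm:flows}.

Every residual arc created in Step~3 is the reversal $\bar a=(y\to x)$ of a tight arc $a=(x\to y)$. Since $\len(a)+\len(\bar a)=1$, we have $d(x)=d(y)+\len(\bar a)-1$. So $\bar a$ satisfies~\eqref{eq:labels} and is not tight. As we augmented along a blocking flow, every residual $s$--$t$ path now contains an arc that is not tight. Summing~\eqref{eq:labels} along such a path shows that its length is at least $d(t)+1$.
\end{proof}

\begin{claim}\label{cl:count}
Suppose that $\calN'$ has a flow $f^\star$ of value $q$ and volume at most $L$. If $f$ has value $q-j$ for some $j\ge1$, then $\delta(f)\le L/j$.
\end{claim}

\begin{proof}
The difference $f^\star-f$ is a flow of value $j$ in the residual network of $f$, so it decomposes into $j$ unit $s$--$t$ paths and some cycles. The forward copy of an arc $a$ is used at most $f^\star(a)$ times, and backward arcs have length zero. Hence the $j$ paths have total length at most $L$.
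\end{proof}

Suppose that such a flow $f^\star$ exists. By Claim~\ref{cl:phase}, we have $\delta(f)\ge K$ at the end of Stage~I. By Claim~\ref{cl:count}, the value of $f$ is then at least $q-L/K\ge q-K$. Each augmentation in Stage~II adds at least one unit, so we finish with a flow of value $q$. Whether or not $f^\star$ exists, the two stages take $\tilde O(mK)$ time. \qed

\begin{thebibliography}{BFSW26}

\bibitem[AA88]{AA88}
A.~Aggarwal and R.~J. Anderson.
A random NC algorithm for depth first search.
\emph{Combinatorica}, 8(1), 1988.

\bibitem[BCK+23]{BCK23}
J.~van den Brand, L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, S.~Sachdeva, and A.~Sidford.
A deterministic almost-linear time algorithm for minimum-cost flow.
In \emph{FOCS}, 2023. arXiv:2309.16629.

\bibitem[BFSW26]{BFSW26}
S.~Bhattacharya, E.~Farokhnejad, T.~Saranurak, and H.~Wang.
Minimum degree spanning tree: $(1+\epsilon,1)$-approximation in near-linear time.
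arXiv:2607.11413, 2026.

\bibitem[BFW26]{BFW26}
S.~Bhattacharya, E.~Farokhnejad, and H.~Wang.
Additive one approximation for minimum degree spanning tree: Breaking the $O(mn)$ time barrier.
arXiv:2602.23448, 2026.

\bibitem[BLL+21]{BLL21}
J.~van den Brand, Y.~T. Lee, Y.~P. Liu, T.~Saranurak, A.~Sidford, Z.~Song, and D.~Wang.
Minimum cost flows, MDPs, and $\ell_1$-regression in nearly linear time for dense instances.
In \emph{STOC}, 2021.

\bibitem[CKL+22]{CKL22}
L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, and S.~Sachdeva.
Maximum flow and minimum-cost flow in almost-linear time.
In \emph{FOCS}, 2022.

\bibitem[CQT21]{CQT21}
C.~Chekuri, K.~Quanrud, and M.~R. Torres.
Fast approximation algorithms for bounded degree and crossing spanning tree problems.
In \emph{APPROX}, 2021. arXiv:2011.03194.

\bibitem[DHZ20]{DHZ20}
R.~Duan, H.~He, and T.~Zhang.
Near-linear time algorithm for approximate minimum degree spanning trees.
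In \emph{LATIN}, 2020. arXiv:1712.09166.

\bibitem[Din70]{Din70}
E.~A. Dinic.
Algorithm for solution of a problem of maximum flow in networks with power estimation.
\emph{Soviet Math. Doklady}, 11, 1970.

\bibitem[DP20]{DP20}
R.~Duan and S.~Pettie.
Connectivity oracles for graphs subject to vertex failures.
\emph{SIAM J. Comput.}, 49(6), 2020.

\bibitem[FJ81]{FJ81}
G.~N. Frederickson and J.~J\'aJ\'a.
Approximation algorithms for several graph augmentation problems.
\emph{SIAM J. Comput.}, 10(2), 1981.

\bibitem[FKK+97]{FKK97}
S.~P. Fekete, S.~Khuller, M.~Klemmstein, B.~Raghavachari, and N.~Young.
A network-flow technique for finding low-weight bounded-degree spanning trees.
\emph{J. Algorithms}, 24(2), 1997.

\bibitem[FR90]{FR90}
M.~F\"urer and B.~Raghavachari.
An NC approximation algorithm for the minimum degree spanning tree problem.
In \emph{Allerton Conference on Communication, Control and Computing}, 1990.

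\bibitem[FR92]{FR92}
M.~F\"urer and B.~Raghavachari.
Approximating the minimum degree spanning tree to within one from the optimal degree.
In \emph{SODA}, 1992.

\bibitem[FR94]{FR94}
M.~F\"urer and B.~Raghavachari.
Approximating the minimum-degree Steiner tree to within one of optimal.
\emph{J. Algorithms}, 17(3), 1994.

\bibitem[Goe06]{Goe06}
M.~X. Goemans.
Minimum bounded degree spanning trees.
In \emph{FOCS}, 2006.

\bibitem[GR98]{GR98}
A.~V. Goldberg and S.~Rao.
Beyond the flow decomposition barrier.
\emph{J. ACM}, 45(5), 1998.

\bibitem[HK73]{HK73}
J.~E. Hopcroft and R.~M. Karp.
An $n^{5/2}$ algorithm for maximum matchings in bipartite graphs.
\emph{SIAM J. Comput.}, 2(4), 1973.

\bibitem[KUW86]{KUW86}
R.~M. Karp, E.~Upfal, and A.~Wigderson.
Constructing a perfect matching is in Random NC.
\emph{Combinatorica}, 6(1), 1986.

\bibitem[KV94]{KV94}
S.~Khuller and U.~Vishkin.
Biconnectivity approximations and graph carvings.
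\emph{J. ACM}, 41(2), 1994.

\bibitem[SL07]{SL07}
M.~Singh and L.~C. Lau.
Approximating minimum bounded degree spanning trees to within one of optimal.
In \emph{STOC}, 2007.

\bibitem[ST83]{ST83}
D.~D. Sleator and R.~E. Tarjan.
A data structure for dynamic trees.
\emph{J. Comput. Syst. Sci.}, 26(3), 1983.

\bibitem[Tar72]{Tar72}
R.~E. Tarjan.
Depth-first search and linear graph algorithms.
\emph{SIAM J. Comput.}, 1(2), 1972.

\bibitem[Win89]{Win89}
S.~Win.
On a connection between the existence of $k$-trees and the toughness of a graph.
\emph{Graphs and Combinatorics}, 5, 1989.

\end{thebibliography}

\appendix

\section{A Parallel Implementation: Proof of Corollary~\ref{cor:other}(b)}\label{app:parallel}

We use two published results. A depth-first search tree of an undirected graph, with a prescribed root, can be constructed in randomized NC~\cite{AA88}. So can a maximum flow in a directed network whose capacities are given in unary~\cite{KUW86}. In both cases, repetition makes the failure probability polynomially small.

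Compute $S$. The relation $u\in D_v$ is a transitive closure, and so it is computable in NC. From it we obtain, in NC, the depths, the set $R$, and the network $\calN$ for the bounds $b\equiv k$, for all $k\in\{1,\dots,n\}$ at once. Compute maximum flows in these $n$ networks in parallel, and take the smallest $k$ for which the value is $q$. By Lemma~\ref{lem:relax} and property~\ref{item:toflow} of Lemma~\ref{lem:flow}, we have $k\le\Delta^\star$.

The up arcs with positive flow give a valid cover. In the rounding step, each edge $e(v)$ is the minimum of an explicit set $F_v$, and all these minima can be computed independently. The edges of $T$ are then determined by the rule at the end of Section~\ref{sec:round}. Thus the rounding step is in NC, and it returns a spanning tree of maximum degree at most $k+1\le\Delta^\star+1$. \qed

\section{Brief Discussion on the Remaining Subpolynomial Factor}\label{app:balancing}

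In \emph{bipartite load balancing}, we are given a bipartite graph with $m$ edges between jobs and machines, with no isolated nodes. Each job must be assigned to an adjacent machine. Let $\lambda^\star$ be the least possible value of the maximum number of jobs on a machine.

\begin{proposition}
An assignment with at most $\lambda^\star+2$ jobs on each machine can be computed in $O(m)$ time, plus the time to find a spanning tree of maximum degree at most $\Delta^\star+1$ in a graph with $O(m)$ edges.
\end{proposition}

\begin{proof}
Add a new node $r$, and a path that starts at $r$ and runs through all the machines. This path and the edges of an optimal assignment form a spanning tree of the new graph, so $\Delta^\star\le\lambda^\star+2$. Take any spanning tree of maximum degree at most $\Delta^\star+1\le\lambda^\star+3$, and root it at $r$. The parent of each job is an adjacent machine, and we assign the job to it. Every machine has a parent, so it has at most $\lambda^\star+2$ children.
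\end{proof}

Thus the additive one approximation of MDST lies between two flow problems. It is at least as hard as load balancing with additive error two and, by Theorem~\ref{thm:reduction}, at most as hard as $O(\log n)$ exact maximum flow computations.

\end{document}
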